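\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Arithmetic monodromy for the Hitchin connection}
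\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a curve of genus $g$, the space of generalized theta functions of rank $2$, odd degree and level $8$ splits into summands indexed by the $2$-torsion points of the Jacobian. For every $g\geq 3$ we prove that the Hitchin connection has arithmetic monodromy on the sum of the $2^{2g}-1$ summands with non-zero index. In particular, a finite index subgroup of the mapping class group maps onto a cocompact lattice in a simple Lie group of higher rank.
\end{abstract}

\maketitle

\section{Introduction}

For a smooth complex projective curve $C$ of genus $g$ with a point $x$, let $\mathrm{N}_C$ be the moduli space of stable rank-$2$ bundles with determinant $\mathcal{O}(x)$, and let $\cL$ be the ample generator of its Picard group. The sections of $\cL^{\otimes k}$ are the generalized theta functions of odd degree and level $2k$. In a family $\cC\to\cB$ of pointed curves they form a vector bundle with a projectively flat connection, constructed by Hitchin \cite{H}. We study its monodromy at level $8$, that is, on the space
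$$Z=H^0(\mathrm{N}_C,\cL^{\otimes 4}),\qquad C=\cC_b .$$
There is a natural decomposition $Z=\bigoplus_\eta Z_\eta$ indexed by $\eta\in H^1(C,\ZZ/2)$, which we recall in section 3.

Our main result is the following.

\bigskip

{\bf Theorem.} {\em Let $g\geq 3$. Assume that the image of $\pi_1(\cB,b)$ in the mapping class group $\Mod_g$ has finite index and acts trivially on $H^1(C,\ZZ/2)$. Then the monodromy representation of the Hitchin connection
$$\pi_1(\cB,b)\longrightarrow\prod_{\eta\neq 0}\PU(Z_\eta)$$
has arithmetic image. More precisely, each $Z_\eta$ with $\eta\neq0$ is the complexification of a Hermitian $\ZZ[e^{2i\pi/5}]$-lattice $L_\eta$, and the image is commensurable with $\prod_{\eta\neq0}\PU(L_\eta)$. Galois conjugation embeds each $\PU(L_\eta)$ as a cocompact lattice in a group $\PU(a,b)$ with $a,b\geq 3$.}

\bigskip

For instance, if $g=3$ then $\dim Z=5145$, and the theorem describes the monodromy on $63$ summands of dimension $80$. The proof also shows that for $g\geq3$ the stabilizer of $\eta\neq0$, a subgroup of index $2^{2g}-1$ in $\Mod_g$, surjects onto a cocompact lattice of $\PU(a,b)$.

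\bigskip

Laszlo, Pauly and Sorger \cite{LPS}, building on Masbaum's work \cite{Mas} in Topological Quantum Field Theory, exhibited elements of infinite order in the monodromy of the Hitchin connection for trivial determinant and level $l\neq1,2,4,8$. For the $\SO(3)$-theories at prime roots of unity more is known. The monodromy preserves a lattice \cite{GM} and is dense in the projective unitary group \cite{FLW}, \cite{LW}, and for $g\geq3$ its reductions modulo unramified primes have been determined \cite{DGS}. The basic remaining question, raised for instance in \cite{F}, is whether a quantum representation has finite index in the arithmetic group containing it; see also \cite{FP}. Deroin and March\'e \cite{DeM} found five small punctured surfaces for which the image is a lattice of real rank one. As far as we know, no summand of a unitary quantum representation of a closed surface of genus $g\geq 3$ was known to have infinite arithmetic image. Our theorem provides such summands in every genus $g\geq3$. It does not settle the question for the $\SO(3)$-theories themselves (see Remark \ref{limits}).

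The known arithmeticity theorems for homological representations of mapping class groups and braid groups \cite{Lo}, \cite{GLLM}, \cite{V} rely on unipotent elements, and a unitary group contains none. We proceed as follows. Tutte's golden identity identifies $Z_\eta$ with the anti-invariant part of the Fibonacci space of the double cover defined by $\eta$. For a torus with three holes this part has dimension $7$, and the monodromy contains complex reflections. Among them we find generators of a congruence lattice in $\PU(2,1)$. A strong approximation argument, modelled on Kneser's approach to the congruence subgroup problem \cite{Kn}, \cite[Chapter 9]{PlR}, then enlarges this lattice one dimension at a time. To increase the genus we must isolate one summand in the factorization rules. We do so with a loop which is not simple but has a simple lift to the double cover. The different behaviour of simple and non-simple loops in quantum representations was first exploited by Koberda and Santharoubane \cite{KS}.

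\section{Review of the Fibonacci theory and of arithmetic unitary groups}

\subsection{Notation}

Let $u=e^{2i\pi/5}$, $K=\QQ(u)$ and $F=\QQ(\sqrt5)$. We put
$$\kappa=u+\bar u=0.618\ldots,\qquad \varphi=1+\kappa=\kappa^{-1}=-u^2-u^3,\qquad d=-\kappa .$$
We denote by $\infty_2$ the real place of $F$ given by the inclusion $K\subset\CC$, and by $\infty_1$ the place given by $u\mapsto e^{-4i\pi/5}$. At $\infty_1$ the number $d$ is the golden ratio.

Hermitian forms are linear in the first variable. All our Hermitian $K$-spaces are definite at $\infty_1$, so all their $K$-subspaces are non-degenerate. Signatures, numerical values and the words \emph{positive}, \emph{negative} and \emph{indefinite} refer to $\infty_2$. We write
$$c(v,w)=\frac{|\la v,w\ra|^2}{\la v,v\ra\la w,w\ra}.$$

\subsection{The Fibonacci theory}\label{fib}

This is the $\SO(3)$-theory of \cite{BHMV} at a fifth root of unity. It has two colors, $0$ and $\tau$. To a compact oriented surface $X$ with a coloring $c$ of its boundary components, which we call holes, it associates a Hermitian $K$-space $V(X;c)$ with a projective action of the mapping class group. We write $V(X)$ when all holes have color $\tau$. We use the following standard properties.

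\begin{enumerate}
\item A hole of color $0$ can be filled in. The space of a pair of pants is zero if exactly one hole has color $\tau$, and is a line otherwise. Cutting along a simple closed curve $\gamma$ gives an orthogonal decomposition according to the color of $\gamma$ (the factorization rules).
\item The Dehn twist $T_\gamma$ is represented by the operator $t_\gamma$ acting by $1$ on color $0$ and by $u$ on color $\tau$. The curve operator $C_\gamma$ acts on these summands by $d$ and $1-d$. If $\gamma$ meets $\gamma'$ once, $C_\gamma$ maps the summand where $\gamma'$ has color $0$ into the summand where it has color $\tau$.
\item The braiding of $\tau\otimes\tau=0\oplus\tau$ has eigenvalues $\bar u$ and $-u^2$.
\item The group generated by the $t_\gamma$ preserves a $\ZZ[u]$-lattice \cite{GM}.
\item If $X$ is a sphere with at least four holes, or has genus at least $2$, then the $t_\gamma$ generate a dense subgroup of $\PU(V(X))$ at the place $\infty_1$ \cite[section 6]{FLW}.
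\end{enumerate}
The space of a closed surface of genus $g$ has dimension
$$f_g=(2+d)^{g-1}+(3-d)^{g-1}.$$

\subsection{Double covers}\label{covers}

Let $R$ be either the torus with $n$ holes $R_n$ or the closed surface $\Sigma_g$. Let $\alpha\subset R$ be a non-separating curve, and let $\eta\in H^1(R,\ZZ/2)$ be the intersection number with $\alpha$. We call a curve \emph{even} or \emph{odd} according to the value of $\eta$. The associated double cover $\wt R$ consists of two copies of the surface $S$ obtained by cutting $R$ along $\alpha$. Let $V_{ab}$ be the space of $S$ with colors $a,b$ on the two new holes and $\tau$ on the others. Then
$$V(\wt R)=\bigoplus_{a,b}V_{ab}\otimes V_{ba},$$
and the deck transformation is represented by the involution $\iota$ exchanging the two factors. Its $(-1)$-eigenspace is
\begin{equation}\label{three}
V^-(R)=\Lambda^2V_{\tau\tau}\ \oplus\ (V_{0\tau}\otimes V_{\tau0})\ \oplus\ \Lambda^2V_{00}.
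\end{equation}
Since $\iota$ has positive trace, $V^-(R)$ is the smaller of the two eigenspaces. In particular, an operator commuting with $\iota$ up to a scalar preserves $V^-(R)$.

Let $G(R)$ be the group of mapping classes of $R$ having a lift to $\wt R$ which is the identity on the boundary. Thus $G(\Sigma_g)$ is the stabilizer of $\eta$. Such a lift is represented by a product of operators $t_\gamma^{\pm1}$, which is unique up to a root of unity. We denote by
$$\Gamma(R)\subset \mathrm{U}(V^-(R))$$
the group formed by these operators and their multiples by the roots of unity of $K$. It preserves a $\ZZ[u]$-lattice. Every simple closed curve $\gamma\subset R$ gives an element $\vartheta_\gamma\in\Gamma(R)$. If $\gamma$ is even, with lifts $\gamma'$ and $\gamma''$, then $\vartheta_\gamma=t_{\gamma'}t_{\gamma''}$ represents $T_\gamma$. If $\gamma$ is odd, with preimage $\wt\gamma$, then $\vartheta_\gamma=t_{\wt\gamma}$ represents $T_\gamma^2$. In both cases $\vartheta_\gamma^5=1$ and $\vartheta_\gamma$ has at most three eigenvalues.

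\subsection{Arithmetic groups}\label{arith}

Let $W$ be an indefinite Hermitian $K$-space. The $F$-group $\SU(W)$ satisfies strong approximation away from $\infty_2$. Its arithmetic subgroups are Zariski dense, and they are cocompact lattices at $\infty_2$ \cite{PlR}. Combined with the theorems of Witt and Hasse--Minkowski, this gives strong approximation for spheres: if $\nu\in F^*$ and the variety $\la w,w\ra=\nu$ has points over all completions of $F$, then its rational points are dense in its adelic points away from $\infty_2$.

We say that $W$ has \emph{higher rank} if its signature $(p,q)$ satisfies $p,q\geq2$. In this case we have two further results.
\begin{itemize}
\item A non-trivial normal subgroup of a lattice of $\PU(p,q)$ has finite index (Margulis' normal subgroup theorem \cite{Mar}).
\item Every arithmetic subgroup of $\SU(W)$ contains a congruence subgroup. Indeed, for Hermitian forms of dimension at least $4$ over a quadratic extension the Margulis--Platonov conjecture holds, and in higher rank the congruence kernel is central \cite[Chapter 9]{PlR}. It is therefore dual to the metaplectic kernel, which is trivial because $\SU(p,q)$ is not topologically simply connected \cite[Theorems 2 and 3]{PR}.
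\end{itemize}

We need one lattice of rank one, the hypergeometric monodromy group with weights $(\frac25,\frac25,\frac25,\frac25,\frac25)$ \cite{DM}. It is the image of the pure mapping class group of the sphere with five marked points, acting projectively on a Hermitian $K$-space of signature $(2,1)$. For $i\in\ZZ/5$ the twist around the points $i,i+1$ acts as a complex reflection of order $5$ in a vector $k_i$, where
$$\la k_i,k_{i+2}\ra=0,\qquad c(k_i,k_{i+1})=|1+u^2|^{-2}=\varphi^2 .$$
By the lantern relation these five twists generate the group.

\begin{thm}[Yamazaki--Yoshida \cite{YY}; see also {\cite[section 3]{Ko}}]\label{YYthm}
This group is the projective image of the principal congruence subgroup of level $1-u$ in the unitary group of a Hermitian $\ZZ[u]$-lattice.
\end{thm}

\section{Conformal blocks of level $8$ and double covers}

Let $\Sigma^\circ$ be $\Sigma_g$ with one hole. For $c\in\{0,2,4,6,8\}$ let $Z(c)$ be its space in the $\SU(2)$-theory of level $8$, the hole having color $c$. The space $Z$ of the introduction is the space of conformal blocks of level $8$ with the weight $8\varpi$ at the point $x$ \cite{BL}. The Hitchin connection corresponds to the WZW connection \cite{L}, \cite{BMW}, whose monodromy is the projective representation $Z(8)$ \cite{AU}. From now on $Z=Z(8)$.

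The color $8$ is invertible, with dimension $1$ and trivial twist. Hence the curve operators of color $8$ define an action of $H_1(\Sigma_g,\ZZ/2)$ on $Z(c)$, as in \cite{BHMV}. Its eigenspaces are the summands $Z(c)_\eta$. By the Verlinde formula, for $c=0$ (upper sign) and $c=8$ (lower sign) we have
$$\dim Z(c)=5^{g-1}\sum_{j=1}^9(\pm1)^{j-1}\Big(\sin\frac{j\pi}{10}\Big)^{2-2g},$$
and each non-zero homology class has trace $5^{g-1}$. This gives
\begin{equation}\label{dims}
\dim Z(c)_\eta=\tfrac12(f_{2g-1}\pm f_g)+5^{g-1}\delta_{\eta,0}.
\end{equation}

The next proposition expresses the known fact that the theory of level $8$ is the permutation orbifold of two Fibonacci theories (see e.g. \cite{EJP}). We include a proof, based on the skein-theoretic form of the golden identity \cite{FK}, \cite{AK}.

\begin{prop}\label{golden}
For $g\geq2$ and $\eta\neq0$, the projective representations of the stabilizer of $\eta$ on $Z_\eta$ and on $V^-(\Sigma_g)\otimes_{\infty_1}\CC$ are isomorphic.
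\end{prop}

\begin{proof}
In this proof we work at $\infty_1$. By the factorization rules for the double of $\Sigma^\circ$, the skein algebra of $\Sigma^\circ$ in the theory of level $8$ is $\bigoplus_c\End\,Z(c)$. It has a basis given by the admissible colorings of a trivalent spine. Conjugation by a curve of color $8$ multiplies a colored graph by the sign given by the intersection number of the curve with the odd part of the graph. So the commutant of $H_1(\Sigma_g,\ZZ/2)$ is the skein algebra $\cS$ of the category of even colors, and
$$\cS=\bigoplus_{c,\eta'}\End\,Z(c)_{\eta'}.$$

The category of even colors is obtained, by killing negligible morphisms, from that of trivalent ribbon graphs of color $2$. In the latter a loop has value $d^2$, a tadpole vanishes, a bigon equals a strand, and
$$I-H=(\mathrm{Id}-E)/(d^2-1).$$
Here $E$ is the cap followed by the cup, and $I,H$ are the two planar trees with four ends. The crossing has eigenvalues $q^{-2},-q^{-1},q$ on the colors $0,2,4$, where $q=-u$ becomes $e^{i\pi/5}$ at $\infty_1$.

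Replace every graph by two copies of it, each in its own Fibonacci theory. There one has $I=\mathrm{Id}-E/d$ and $H=E-\mathrm{Id}/d$, so
$$I\otimes I-H\otimes H=(1-d^{-2})(\mathrm{Id}\otimes\mathrm{Id}-E\otimes E),$$
and $1-d^{-2}=1/(d^2-1)$. The doubled crossing has eigenvalues $\bar u^2,u^4,-u$, as required. The other relations are clear, and negligible morphisms go to zero by unitarity. Therefore taking the preimage of a graph in $\wt\Sigma_g\times[0,1]$ defines an action of $\cS$ on $V(\wt\Sigma_g)\otimes\CC$. This action commutes with $\iota$.

It follows that $V^-(\Sigma_g)\otimes\CC$ is a direct sum of modules $Z(c)_{\eta'}$. The boundary curve with color $2$ acts on it by $d^2$, which forces $c\in\{0,8\}$. Its dimension is $\frac12(f_{2g-1}-f_g)$. By \eqref{dims} it is a single module $Z(8)_{\eta'}$ with $\eta'\neq0$. The isomorphism class of this module is invariant under the stabilizer of $\eta$, so $\eta'=\eta$. By Schur's lemma, the projective action of the stabilizer is determined by its action on $\cS$.
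\end{proof}

\section{Enlarging congruence subgroups}

In this section $V$ is a Hermitian $K$-space and $\Gamma$ is any subgroup of its unitary group. For a subspace $W$ we let $\SU(W)$ act trivially on $W^\perp$. We say that $W$ is \emph{full} if $\Gamma$ contains a congruence subgroup of $\SU(W)$. Subspaces and $\Gamma$-translates of a full subspace are full.

\begin{prop}\label{hyper}
Let $U\subset V$ have higher rank. If $U$ contains two distinct full hyperplanes with indefinite intersection, then $U$ is full.
\end{prop}

\begin{proof}
Write the hyperplanes as $a^\perp$ and $b^\perp$ with $a,b\in U$, and let $P$ be their intersection. Let $G=\SU(U)$, and let $G_a,G_b$ be the stabilizers of $a,b$. Choose a compact open subgroup $C=\prod C_\fp$ of the finite adelic points of $G$ such that $\Gamma_a=G_a(F)\cap C$ and $\Gamma_b=G_b(F)\cap C$ lie in $\Gamma$. We show that the group $\Gamma'$ generated by $\Gamma_a$ and $\Gamma_b$ contains a congruence subgroup.

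Fix a lattice $L\subset U$. Choose a finite set $S$ of places of $F$, with $\infty_1\in S$ and $\infty_2\notin S$, such that the following holds for all primes $\fp\notin S$: the prime $\fp$ does not divide $10$, the lattice $L_\fp$ is unimodular and contains $a$ and $b$, we have $C_\fp=\SU(L_\fp)$, and $\la a,a\ra$, $\la b,b\ra$ and the Gram determinant of $a,b$ are units at $\fp$.

A vector is \emph{primitive} at $\fp$ if it is non-zero modulo each prime $\fP$ of $K$ above $\fp$. We recall two local facts for $\fp\notin S$. A unimodular lattice of rank at least $2$ contains a hyperbolic plane, hence primitive vectors of any given integral norm. In rank at least $3$, its special unitary group is transitive on these vectors.

Let $\cX$ be the set of $v\in U$ with $\la v,v\ra=\la a,a\ra$ and $v\in L_\fp$ for all $\fp\notin S$. We denote by $v^a,v^b,v^P$ the projections of $v$ to $a^\perp,b^\perp,P$. If $v^P$ is primitive at $\fp$, so are $v^a$ and $v^b$. We say that $\la v,b\ra$ is \emph{large} if $|c(v,b)|>1$, and similarly for $\la v,a\ra$. We start with three observations. The first two also hold with $a$ and $b$ exchanged.

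\medskip

(A) {\em Let $v,v'\in\cX$, with $\la v,b\ra=\la v',b\ra$ large. If $v'\in(C_\fp\cap G_b)v$ for all primes $\fp$, then $v'\in\Gamma_bv$.}

By Witt's theorem $v'=hv$ with $h\in G_b(F)$. By assumption also $v'=kv$ with $k\in C\cap G_b$. The plane spanned by $b$ and $v$ is indefinite, and so is its orthogonal complement $Q$ in $U$, because $U$ has higher rank. Strong approximation for $\SU(Q)$ gives $h^{-1}k=h'k'$ with $h'\in\SU(Q)(F)$ and $k'\in C\cap\SU(Q)$. Then $hh'\in\Gamma_b$ maps $v$ to $v'$.

The local assumption holds at $\fp\notin S$ if $v^b$ and $v'^b$ are primitive. It holds at any $\fp$ if $v$ and $v'$ are sufficiently close to a given vector $v_0$ with $v_0^b\neq0$. This is the implicit function theorem, since $G_b$ is transitive on the spheres of non-zero norm in $b^\perp$.

\medskip

(B) {\em Let $v\in\cX$ with $v^b\neq0$. Any finite set of non-empty open conditions on $k\in\Gamma_b$, imposed in $G_b(F_{\infty_1})$ and in groups $C_\fp\cap G_b$, is satisfied by some $k$ for which $\la kv,a\ra$ is large and $(kv)^P\neq0$.}

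By strong approximation, the $k$ satisfying the conditions are Zariski dense in $G_b$. The function $k\mapsto\la kv,a\ra$ is not constant. Its values on $\Gamma_b$ lie in a fractional ideal and are bounded at $\infty_1$, so only finitely many of them are not large. Hence the $k$ to be avoided lie in a proper subvariety.

\medskip

(C) {\em Let $v\in\cX$ with $v^P\neq0$, and let $T$ be the union of $S$ with finitely many primes. Let $\lambda,\mu\in K$ be integral outside $S$ and sufficiently close at $T$ to $\la v,a\ra,\la v,b\ra$. Then there is $v'\in\cX$, in a prescribed neighbourhood of $v$ at $T$, such that $\la v',a\ra=\lambda$, $\la v',b\ra=\mu$ and $v'^P$ is primitive outside $T$.}

The numbers $\lambda,\mu$ determine $v'-v'^P$ and the norm $\nu$ of $v'^P$. At $T$ the number $\nu$ is close to $\la v^P,v^P\ra\neq0$. The sphere of norm $\nu$ in $P$ has points near $v^P$ at $T$, obtained by rescaling. It has points at $\infty_2$, since $P$ is indefinite, and primitive points at the primes outside $T$. Primitivity is automatic where $\nu$ is a unit. So strong approximation for this sphere proves (C).

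\medskip

Call $v\in\cX$ \emph{good} if $\la v,a\ra$ and $\la v,b\ra$ are large and $v^P$ is primitive outside $S$. We claim that {\em the orbit $\Gamma'v$ of any $v\in\cX$ contains good vectors arbitrarily close to $v$ at $S$.}

After one or two applications of (B), with elements close to $1$ at $S$, we may assume that $\la v,b\ra$ is large. Then $v^b\neq0$. Let $T$ be the union of $S$ with the finite set of primes where $v^b$ is not primitive.

For $\fp\in T\setminus S$ there is $k_\fp\in C_\fp\cap G_b$ such that $(k_\fp v)^a$ is primitive. To see this, let $\fP$ lie above $\fp$. If $v^b\equiv0$ modulo $\fP$, then $k_\fp v$ is congruent to a non-zero multiple of $b$, and there is no condition at $\fP$. Otherwise it suffices that $k_\fp v^b$ be not proportional to $a^b$ modulo $\fP$. The orbit of the line through $v^b$ modulo $\fP$ has at least three elements, so this excludes at most a third of the group. There are at most two primes $\fP$, hence $k_\fp$ exists.

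By (B) we find $k\in\Gamma_b$, close to $1$ at $S$ and to $k_\fp$ at $T\setminus S$, with $\la kv,a\ra$ large and $(kv)^P\neq0$. Apply (C) to $kv$ and $T$, keeping the products with $a$ and $b$ unchanged. By (A), the resulting vector $v_1$ lies in $\Gamma_bv$. Moreover $v_1^a$ is primitive at every prime outside $S$. Now apply (C) in the same way to $v_1$ and $S$. We get a good vector, which lies in $\Gamma_av_1$ by (A). This proves the claim.

Fix a good vector $v_0=\gamma_0a$ with $\gamma_0\in\Gamma'$, and let $v\in\cX$ be sufficiently close to $v_0$ at $S$. We show that $v\in\Gamma'v_0$. By the claim we may assume that $v$ is good. By (C) there is a good vector $w$, close to $v_0$ at $S$, with $\la w,a\ra=\la v,a\ra$ and $\la w,b\ra=\la v_0,b\ra$. By (A) we have $w\in\Gamma_bv_0$ and $v\in\Gamma_aw$.

Finally let $h\in G(F)\cap C$ be close to $1$ at $S$. Applying the previous paragraph to $\gamma_0ha$ we get $ha=\gamma a$ with $\gamma\in\Gamma'$. Then $\gamma^{-1}h\in G_a(F)\cap C=\Gamma_a$, so $h\in\Gamma'$. Thus there is a congruence subgroup $\Lambda$ such that $\Gamma'$ contains all elements of $\Lambda$ close to $1$ at $\infty_1$. These elements generate $\Lambda$, because $\Lambda$ is dense in the connected group $G(F_{\infty_1})$.
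\end{proof}

\begin{cor}\label{maximal}
Let $W$ be a full subspace of higher rank which is maximal for inclusion. For every $g\in\Gamma$ the subspace $gW$ is equal or orthogonal to $W$. If $g^5=1$ and $g$ has at most four eigenvalues, then $gW=W$.
\end{cor}

\begin{proof}
Suppose that $gW$ is neither equal nor orthogonal to $W$. Then it contains an indefinite plane $\Pi$ lying neither in $W$ nor in $W^\perp$. The group $\Gamma\cap\SU(\Pi)$ is irreducible on $\Pi$, so it contains an element $h$ with $hW\neq W$. As $\dim W\geq4$, there is a non-zero vector $w\in W\cap\Pi^\perp\subset W\cap hW$.

Choose $w'\in hW\setminus W$ whose norm has the sign opposite to that of $w$. The plane $\Pi'$ spanned by $w,w'$ is full and indefinite, and $\Pi'\cap W=Kw$. Take $h'\in\Gamma\cap\SU(\Pi')$ with $h'w\notin Kw$. Then $W$ and $h'W$ are distinct full hyperplanes of $W+Kw'$. Their intersection is a hyperplane of $W$, so it is indefinite. By Proposition \ref{hyper} the space $W+Kw'$ is full, contrary to maximality.

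If $g^5=1$ and $gW\neq W$, then $g$ cyclically permutes five mutually orthogonal subspaces, so it has five eigenvalues.
\end{proof}

\section{Arithmetic monodromy for the torus with three holes}

In this section $V^-=V^-(R_3)$ and $\Gamma=\Gamma(R_3)$. For $v\neq0$ in $V^-$, let $r_v$ be the complex reflection multiplying $v$ by $u$. We call $v$ a \emph{root} if $r_v\in\Gamma$. The set of roots is $\Gamma$-invariant.

\subsection{An explicit model}\label{model}

We place the holes $p_1,p_2,p_3$ on a horizontal circle of $\RR^2/\ZZ^2$, and we take for $\alpha$ a diagonal curve. Then horizontal and vertical curves are odd. Let $\beta_1,\beta_2,\beta_3$ be vertical curves such that $p_i$ lies in the annulus $A_i$ between $\beta_i$ and $\beta_{i+1}$, indices being taken modulo $3$. Let $\beta'$ be a horizontal curve passing below the three holes.

Pushing $p_i$ once around $A_i$ lifts to a mapping class $D_i$ of $\wt R_3$. It is supported in $\wt A_i$ and exchanges the two holes above $p_i$. Its square is $T_{\wt\beta_i}T_{\wt\beta_{i+1}}^{-1}$, and $D_1D_2D_3$ is isotopic to the deck transformation.

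\begin{prop}\label{basis}
After rescaling the Hermitian form, $V^-$ has a basis $e_1,e_2,e_3$, $z_0,z_1,z_2,z_3$ with the following properties.
\begin{enumerate}
\item The $e_i$ are orthonormal and orthogonal to the $z_j$, and
$$\la z_j,z_j\ra=-4\kappa,\qquad \la z_j,z_k\ra=\kappa\quad(j\neq k).$$
In particular the signature is $(3,4)$.
\item $D_i$ is represented by an operator $Y_i$ which multiplies $e_i,e_{i+1},e_{i+2}$ by $u^2,u^3,1$. It exchanges $z_0$ with $z_i$ and exchanges the two other $z_j$.
\item The $e_i$ are roots, and so are all the vectors
$$[a,b,c;j]=u^ae_1+u^be_2+u^ce_3+z_j ,$$
which have norm $N=3-4\kappa$. The vector $[0,0,0;0]$ spans the fixed line of $\vartheta_{\beta'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Cutting along the three curves $\wt\beta_i$ gives
$$V(\wt R_3)=\bigoplus_{c_1,c_2,c_3}\ \bigotimes_{i}V_i(c_i,c_{i+1}),$$
where $V_i$ is the space of the four-holed sphere $\wt A_i$. It has dimension $2$ for the colors $(\tau,\tau)$, and $1$ otherwise. We normalize $D_i$ to act by $1$ on $V_i(0,0)$. Then $D_i=\varepsilon_i\,t_{\wt\beta_i}^3t_{\wt\beta_{i+1}}^{-3}$, where $\varepsilon_i$ is an involution of the $i$-th factor.

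If one end of $\wt A_i$ has color $0$, then $D_i$ is, up to a scalar, the braiding of the two holes or its inverse. The ratio of the braiding eigenvalues has order $10$, so $\varepsilon_i=-1$ on $V_i(0,\tau)$ and on $V_i(\tau,0)$. On $V_i(\tau,\tau)$ both signs occur. Indeed, $D_i$ conjugates one Dehn twist to another, and these two twists generate a dense subgroup of $\PU(2)$.

The involution $\varepsilon_1\varepsilon_2\varepsilon_3$ is proportional to $\iota$. Its $(-1)$-eigenspace is the sum of a $4$-dimensional space $E$, where all $c_i$ are $\tau$, and of three lines $Ke_i$. On $Ke_i$ only the color $c_i$ is $0$, and all three signs are $-1$. As $\dim V(\wt R_3)=18$, this eigenspace is $V^-$. Put $Y_i=-D_i$. These operators act on the $e_j$ as stated. On $E$ they are commuting involutions with product $1$.

We have $u\vartheta_{\beta_i}^{-1}=r_{e_i}$. Every odd curve is equivalent to $\beta_1$ under the stabilizer of $\eta$. So for every odd curve $\gamma$, the fixed space of $\vartheta_\gamma$ is a line spanned by a root $e_\gamma$. In the same way, $e_\gamma\perp e_{\gamma'}$ if $\gamma$ and $\gamma'$ cobound an annulus with one hole, and the number $m=c(e_\gamma,e_{\gamma'})$ is the same for all odd curves meeting once. In the latter case the two roots are not proportional, since $\beta'$ meets both $\beta_1$ and $\beta_2$ once.

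We compute $m$ with the curves $\beta_1$ and $T_\alpha\beta_1$. Since $\dim V_{00}=1$, formula \eqref{three} shows that $A=\bar u\vartheta_\alpha$ has only the eigenvalues $1$ and $u$. So the plane spanned by $e_1$ and $Ae_1$ is invariant and irreducible under $A$ and $r_{e_1}$. The element $(T_\alpha T_{\beta_1}^2)^2$ commutes with both twists. Hence on this plane $Ar_{e_1}^{-1}$ is not scalar but has scalar square, and its trace vanishes:
$$1+u+(\bar u-1)\frac{\la Ae_1,e_1\ra}{\la e_1,e_1\ra}=0 .$$
Therefore $m=|1+u|^2/|1-u|^2=1/N$.

Let $x=e_{\beta'}$. We take for $e_i$ the projection of $x$ to the line $Ke_i$, and we rescale the form so that $\la x,x\ra=N$. Then $\la e_i,e_i\ra=1$ and $x=e_1+e_2+e_3+z_0$, where $z_0\in E$ has norm $-4\kappa$. Put $z_i=Y_iz_0$. Pushing $p_i$ in the appropriate direction takes $\beta'$ to the horizontal curve passing above $p_i$ and below the other holes. Hence $\la Y_ix,x\ra=0$, that is,
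$$\la z_i,z_0\ra=-(1+u^2+u^3)=\kappa .$$
The other products follow from the relations among the $Y_i$. The Gram matrix of the $z_j$ is negative definite, so they form a basis of $E$. Finally, $x$ and the $Y_ix$ are roots of odd curves. Applying powers of the $r_{e_i}$ to them gives all the vectors $[a,b,c;j]$.
\end{proof}

\subsection{A full subspace of dimension three}

Put $(v|w)=(u-1)\la v,w\ra/N$. Then $(w|v)=-u\overline{(v|w)}$. If $w$ has norm $N$, we have
$$r_w^kv=v+[k](v|w)w,\qquad [k]=\frac{u^k-1}{u-1}.$$
Note that $[3]=\varphi u$ and $[-1]=-\bar u$. Consider the four roots
$$x=[0,0,0;0],\quad x'=[0,1,4;0],\quad y=[1,3,3;1],\quad y'=[1,4,2;1].$$
They satisfy $y'-y=u^3(x'-x)$, and they span a subspace $W$ of dimension $3$.

\begin{prop}\label{seed}
The subspace $W$ has signature $(2,1)$ and is full.
\end{prop}

\begin{proof}
Proposition \ref{basis} gives
\begin{gather*}
\la y,x\ra=\la y',x'\ra=u+2u^3+\kappa,\qquad \la x,x'\ra=\la y,y'\ra=1-3\kappa,\\
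\la x,y'\ra=u^3+2\kappa,\qquad \la y,x'\ra=u^2+2\kappa .
\end{gather*}
Since $\varphi N=3\kappa-1$, this means
\begin{gather*}
(y|x)=(y'|x')=-\varphi u^2,\qquad (x|x')=(y|y')=\varphi(1-u),\\
(x|y')=\varphi u,\qquad (y|x')=-\varphi .
\end{gather*}
The root $w=r_x^{-1}y=y+\varphi ux$ satisfies $(w|y')=-1$. We define three more roots of norm $N$:
$$v_2=r_{y'}^3w=y+\varphi u(x-y'),\qquad v_1=-r_{v_2}^3y',\qquad v_3=u^3x' .$$
We find $(v_2|y')=-u^3$, hence $(y'|v_2)=u^3$ and $v_1=-y'-\varphi u^4v_2$. Moreover
$$(v_2|x')=-\varphi+\varphi^2u(1-u+u^2)=u^3 .$$
It follows that
\begin{equation}\label{A3}
(v_1|v_3)=0,\qquad (v_2|v_1)=(v_2|v_3)=1,\qquad (v_1|v_2)=(v_3|v_2)=-u .
\end{equation}
The Gram determinant of the $v_i$ is $N^3(1-2|1-u|^{-2})<0$, and $N>0$. So they form a basis of $W$, and the signature is $(2,1)$.

By \eqref{A3}, the reflections $r_i=r_{v_i}$ satisfy the relations of the braid group $B_4$ and act irreducibly on $W$. The central element $(r_1r_2r_3)^4$ acts on $W$ by a scalar of $K$ with cube $u^{12}$, that is, by $u^4$. Thus $\Gamma$ contains the operators which multiply $W$ by a fifth root of unity and fix $W^\perp$.

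Now consider
\begin{gather*}
h_1=v_1,\qquad h_2=v_3,\qquad h_3=v_3+(1-u)v_2,\\
h_4=v_1+v_3+\varphi^2(1-u)v_2,\qquad h_5=v_1+(1-u)v_2 .
\end{gather*}
These five vectors are roots, because \eqref{A3} gives
$$r_2^2r_3^3v_2=\varphi u\,h_3,\qquad r_2^2r_1^{-1}r_2v_3=h_4,\qquad r_2^2r_1^3v_2=\varphi u\,h_5 .$$
It also gives
$$\la h_i,h_{i+1}\ra=0\quad(i\in\ZZ/5),\qquad c(h_5,h_2)=c(h_5,h_3)=\varphi^2 .$$
These relations determine the five lines up to a $K$-linear similitude. Indeed, $h_5$ and its projections to $Kh_2$ and $Kh_3$ form a basis whose Gram matrix is determined up to a scalar, and the lines $Kh_1$ and $Kh_4$ are orthogonal to $\{h_5,h_2\}$ and $\{h_5,h_3\}$ respectively. The vectors $k_{2i}$ of section \ref{arith} satisfy the same relations.

So the group $\Delta$ generated by the $r_{h_i}$ acts projectively on $W$ as the group of Theorem \ref{YYthm}. Hence there is a congruence subgroup of $\SU(W)$ each element of which has the form $\lambda\delta$ on $W$, with $\lambda\in K$ and $\delta\in\Delta$. Taking determinants gives $\lambda^{15}=1$, hence $\lambda^5=1$. This congruence subgroup therefore lies in $\Gamma$.
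\end{proof}

\begin{prop}\label{base}
The space $V^-(R_3)$ is full for $\Gamma(R_3)$.
\end{prop}

\begin{proof}
Put $s=\frac12((1+u)e_2+(1+\bar u)e_3)$, a vector of norm $\varphi^2/2$. The subspace $W$ contains
$$\hat x=\tfrac12(x+x')=e_1+s+z_0\qquad\text{and}\qquad\hat y=\tfrac12(y+y')=ue_1+u^3s+z_1 .$$
So $U=W+Ke_1$ contains $s+z_0$ and $u^3s+z_1$. Both vectors have norm $\varphi^2/2-4\kappa=-1.16\ldots$, and their product $u^3\varphi^2/2+\kappa$ has modulus $0.88\ldots$. They span a negative definite plane. Hence $e_1\notin W$, and $U$ has signature $(2,2)$.

The subspaces $W$ and $r_{e_1}W$ are distinct full hyperplanes of $U$, with intersection $W\cap e_1^\perp$. This intersection contains the positive vector $x'-x$. It also contains $\hat y-u\hat x$, whose norm is
$$|u^2-1|^2\varphi^2/2-8\kappa-\kappa^2=-0.59\ldots$$
By Proposition \ref{hyper} the space $U$ is full. By Corollary \ref{maximal}, a maximal full subspace containing $U$ is invariant under the reflections in all roots. So it contains every root not orthogonal to $e_1$. These include all the $[a,b,c;j]$, which span $V^-$.
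\end{proof}

\section{Arithmetic monodromy for higher genus}

\subsection{A loop with a simple lift}

\begin{prop}\label{kill}
Let $n\geq3$ and let $p$ be a hole of $R_n$. There is an element of $G(R_n)$ which does not act by a scalar on $V^-(R_n)$, but acts by a scalar on $V(\wt R_n;c)$ whenever at least one of the two holes above $p$ has color $0$.
\end{prop}

\begin{proof}
Embed $R_3$ in $R_n$ with $p_1=p$. By the factorization rules $V^-(R_3)$ is a summand of $V^-(R_n)$, so non-scalarity can be checked on $V^-(R_3)$. We use the notation of section \ref{model}.

Let $\sigma$ be the lift of the half twist exchanging $p_1$ and $p_2$ along the horizontal segment joining them in $A_1\cup A_2$. We choose its direction so that $D_2=\sigma D_1\sigma$, up to twists about the holes, which act by scalars. Put
$$\xi=D_1\cdot\sigma D_2\sigma^{-1}.$$
This is the lift of the mapping class pushing $p_1$ twice around $A_1\cup A_2$ in the same direction, once on each side of $p_2$. That mapping class lies in $G(R_n)$. After a small vertical displacement of $p_1$, the loop can be drawn with monotone vertical coordinate. Each of its two lifts then goes once monotonically around the double cover of the annulus, so it is simple.

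If a hole above $p_1$ has color $0$, we fill it in. Then $\xi$ becomes the push of the other hole along a simple loop, which is a product of powers of disjoint Dehn twists. So $\xi^5$ acts by a scalar on $V(\wt R_n;c)$.

It remains to see that $\xi^5$ is not scalar on $V^-(R_3)$. The eigenvalues of $Y_1Y_2$ are $1,-1,u^2,u^3$, with multiplicities $3,2,1,1$. Its fixed space $B$ is spanned by $e_2$, $z_0+z_3$ and $z_1+z_2$. Since $D_1$ and $\sigma$ commute with $D_1D_2$, they preserve $B$. We work in $B\otimes\CC$ at $\infty_2$ and put $Y=\bar uY_1$. The projection $v=e_2+\frac12(z_0+z_3)$ of $x$ to $B$ satisfies
$$\la v,v\ra=1-\tfrac32\kappa,\qquad\la Yv,v\ra=-\kappa,\qquad\la Y^2v,v\ra=\bar u-\tfrac32\kappa\bar u^2 .$$

As $(D_1\sigma)^2=D_1D_2$, a multiple $J$ of $D_1\sigma$ is a unitary involution of $B\otimes\CC$. The half twist fixes $\beta'$, so $v$ is an eigenvector of $\sigma$, and $Jv=\lambda Yv$ with $|\lambda|=1$. Since $\la Jv,v\ra$ is real, $\lambda=\pm1$. The vectors $v$ and $Yv$ are independent, so $J$ is not scalar. After changing its sign if necessary, $J$ is the reflection of order $2$ in one of the two vectors $\psi=v\mp Yv$.

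On $B$, the element $\xi$ is proportional to $JY^{-1}JY$. This product of two reflections has eigenvalues $1,\mu,\mu^{-1}$, where
$$\mu+\mu^{-1}=4c(\psi,Y\psi)-2 .$$
For $\psi=v-Yv$ we have $\la\psi,\psi\ra\approx1.382$ and $\la Y\psi,\psi\ra\approx-2.368+0.406i$, so $\mu+\mu^{-1}\approx10.09$. For $\psi=v+Yv$ we have $\la\psi,\psi\ra\approx-1.090$ and $\la Y\psi,\psi\ra\approx-0.104-0.406i$, so $\mu+\mu^{-1}\approx-1.41$. Neither value is $2$, $\kappa$ or $-\varphi$. Hence $\mu^5\neq1$, and $\xi^5$ is the required element.
\end{proof}

\subsection{The induction step}

Let $R=R_n$ with $n\geq3$. Let $R'$ be either $R_{n+1}$, obtained by attaching a pair of pants to a hole, or, if $n=2g-2$, the surface $\Sigma_g$ obtained by gluing the holes in pairs. We use the same curve $\alpha$ for $R$ and $R'$.

\begin{prop}\label{step}
If $V^-(R)$ has higher rank and is full for $\Gamma(R)$, then $V^-(R')$ has higher rank and is full for $\Gamma(R')$.
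\end{prop}

\begin{proof}
The factorization rules give an orthogonal decomposition
\begin{equation}\label{fact}
V(\wt R')=V(\wt R)\ \oplus\ \bigoplus_cV(\wt R;c)\otimes M_c .
\end{equation}
Here $c$ runs over the colorings in which some hole has color $0$, and the $M_c$ are multiplicity spaces. The involution $\iota$ of $\wt R'$ restricts to that of $\wt R$ on the first summand. So $V^-(R)\subset V^-(R')$, and its orthogonal complement in $V^-(R')$ lies in the second summand. In particular $V^-(R')$ has higher rank.

We first show that $V^-(R)$ is full for $\Gamma(R')$. The image $\Lambda$ of $G(R)$ in $\PU(V^-(R))$ is an arithmetic lattice, since $\Gamma(R)$ contains a congruence subgroup and preserves a $\ZZ[u]$-lattice. Let $N_c$ be the normal subgroup of $G(R)$ acting by scalars on $V(\wt R;c)$. Its image in $\Lambda$ is non-trivial by Proposition \ref{kill}, so it has finite index by the normal subgroup theorem.

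If two normal subgroups of $G(R)$ have images of finite index in $\Lambda$, so does their commutator subgroup, because its image is normal and, by Zariski density, non-trivial. This commutator subgroup lies in their intersection. Therefore $N'=\bigcap_cN_c$ and $[N',N']$ have images of finite index in $\Lambda$.

Commutators of operators representing elements of $N'$ act as the identity on the second summand of \eqref{fact}, and with determinant $1$ on $V^-(R)$. So $\Gamma(R')$ contains an arithmetic subgroup of $\SU(V^-(R))$. By section \ref{arith} it contains a congruence subgroup.

Now let $W\subset V^-(R')$ be a maximal full subspace containing $V^-(R)$. By Corollary \ref{maximal} it is invariant under all the $\vartheta_\gamma$. Consider the decomposition \eqref{three} for $R'$. Its three summands are the eigenspaces of $\vartheta_\alpha$. The $\vartheta_\gamma$ with $\gamma\subset S$ act irreducibly on each of them. For the two exterior squares this follows from the density statement of section \ref{fib}. For the middle summand, the closure of the image in $\PU(V_{0\tau})\times\PU(V_{\tau0})$ surjects onto both simple factors. Pushing the first new hole along a suitable simple loop acts trivially on the first factor and non-trivially on the second. So this closure is the whole product.

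Thus $W$ is a sum of some of the three summands. It contains the first two, since $V^-(R)$ meets both. If $W\neq V^-(R')$, then $W^\perp=\Lambda^2V_{00}$ is non-zero and invariant under $\vartheta_\beta$, where $\beta$ is a curve meeting $\alpha$ once. It is then invariant under $C_{\wt\beta}$, which is a polynomial in $t_{\wt\beta}$. But $\wt\beta$ meets each lift of $\alpha$ once, so $C_{\wt\beta}$ maps $V_{00}\otimes V_{00}$ into $V_{\tau\tau}\otimes V_{\tau\tau}$. Hence $C_{\wt\beta}$ vanishes on $W^\perp$. This is impossible, as $C_{\wt\beta}$ is invertible.
\end{proof}

\subsection{Proof of the Theorem}

Let $g\geq3$ and $\eta\neq0$. We start from Proposition \ref{base} and apply Proposition \ref{step} along the chain
$$R_3\subset R_4\subset\cdots\subset R_{2g-2}\subset\Sigma_g .$$
We find that $\Gamma(\Sigma_g)$ contains a congruence subgroup of $\SU(V^-(\Sigma_g))$. It also preserves a $\ZZ[u]$-lattice $L_\eta$. By Proposition \ref{golden}, the image of the stabilizer of $\eta$ in $\PU(Z_\eta)$ is therefore commensurable with $\PU(L_\eta)$. The Hermitian form is definite at $\infty_1$, and at $\infty_2$ it has, up to sign, a subspace of signature $(3,4)$. So this image is a cocompact lattice in a group $\PU(a,b)$ with $a,b\geq3$.

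It remains to show that the factors are independent. Let $M\subset\Mod_g$ be the subgroup acting trivially on $H^1(\Sigma_g,\ZZ/2)$. Let $\Lambda_\eta$ be its image in $\PU(Z_\eta)$, and let $M_\eta$ be the kernel. We claim that for distinct non-zero classes $\eta$ and $\eta'$, the image of $M_{\eta'}$ in $\Lambda_\eta$ is non-trivial.

Otherwise $\Lambda_\eta$ is a quotient of $\Lambda_{\eta'}$. By the normal subgroup theorem the quotient map is an isomorphism, and by Mostow rigidity it extends to the ambient Lie groups. Such an isomorphism is induced by a linear or antilinear map, so it preserves the number of distinct eigenvalues. Choose a simple closed curve $\gamma$ with $\eta(\gamma)=1$ and $\eta'(\gamma)=0$. Then $T_\gamma^2\in M$ has at most two eigenvalues on $Z_\eta$. On $Z_{\eta'}$ it has three. Indeed, we can choose the curve $\alpha$ dual to $\eta'$ so that either $\gamma=\alpha$, or $\gamma$ is non-separating in $S$. In the first case we use the three summands of \eqref{three}. In the second case both eigenspaces of $t_\gamma$ on $V_{00}=V(\Sigma_{g-1})$ have dimension at least $2$, and three eigenvalues already occur on $\Lambda^2V_{00}$. This contradiction proves the claim.

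So each $M_{\eta'}$ with $\eta'\neq0,\eta$ has image of finite index in $\Lambda_\eta$. Taking commutators as in the proof of Proposition \ref{step}, we see that the same holds for their intersection. Hence the image of $M$ has finite index in $\prod_{\eta\neq0}\Lambda_\eta$. The image of $\pi_1(\cB,b)$ has finite index in $M$, which completes the proof. \qed

\begin{rem}\label{limits}
The theorem makes no claim about the summand $Z_0$, about trivial determinant, or about other levels. The argument also does not apply to the Fibonacci representation $V(\Sigma_g)$ itself. We would need a full subspace of higher rank to start the induction, and we have found one only in the anti-invariant part.
\end{rem}

\end{document}
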